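\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[letterpaper,hmargin=1.0in,vmargin=1.0in]{geometry}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Limit Theorems for Optimal Codes on the Deletion Channel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the size of the best codes for the deletion channel. This channel is the basic model for loss of synchronization. It removes each letter of a word independently with probability $d$, and the receiver is not told which letters were removed. Dobrushin proved in 1967 that it has a capacity $C$.

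Our main result is that for every finite alphabet and every $0<d<1$, the largest code of length $n$ with error probability $\eps$ has $\exp(nC+\sqrt{nV}\,\Phi^{-1}(\eps)+o(\sqrt n))$ words, where $\Phi$ is the Gaussian distribution function and $0<V<\infty$. This settles the second order coding problem for the deletion channel, whose memoryless counterpart was solved by Strassen in 1962. We also prove that exactly one stationary input achieves the capacity, and that the capacity is a continuously differentiable function of $d$.
\end{abstract}

\section{Introduction}
\label{s:intro}
Optimal codes for memoryless channels are well understood. Far less is known when the sender and the receiver can lose synchronization, and the simplest model of this is the following. Fix an alphabet $\A$ with $q\geq 2$ letters and a number $0<d<1$, and put $p=1-d$. The {\bf deletion channel} takes a word $x\in\A^n$, deletes each letter independently with probability $d$, and outputs the remaining letters in order. The probability of the output $y$ is
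\[
W(y\mid x)=\binom{x}{y}\,p^{|y|}d^{\,n-|y|},
\]
where $|y|$ is the length of $y$ and $\binom{x}{y}$ is the number of occurrences of $y$ as a subsequence of $x$.

A {\bf code} of length $n$ and size $M$ consists of words $x(1),\ldots,x(M)\in \A^n$ and a map $\psi$ from output words to $[M]:=\{1,\ldots,M\}$. It has {\bf error} at most $\eps$ if for every $u\in[M]$ the output $Y$ of $x(u)$ satisfies $\P(\psi(Y)\neq u)\leq\eps$. Let $M^*(n,\eps)$ be the largest size of such a code.

Let the input $X$ have law $P$ on $\A^n$, and let $Q_P$ be the law of the output $Y$. The {\bf information density} and the {\bf mutual information} are
\[
\imath_P(x,y)=\log\frac{W(y\mid x)}{Q_P(y)},\qquad I(P)=I(X;Y)=\E\,\imath_P(X,Y).
\]
All logarithms are natural. Put $C_n=\max_P I(P)$. The {\bf capacity} is $C=C(d)=\lim_n C_n/n$. By the coding theorem of Dobrushin \cite{Dob67} and the strong converse of Ahlswede and Wolfowitz \cite{AhlWol71}, we have $\log M^*(n,\eps)=nC+o(n)$ for each $0<\eps<1$.

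For a memoryless channel, Strassen \cite{Str62} showed that the next term is a Gaussian quantile times $\sqrt n$. This term describes how long a code must be in order to operate close to capacity. For the deletion channel, as far as we know, not even its order has been determined for any $d\in(0,1)$. Our main result gives it for all $d$. We write $\Phi$ for the standard Normal distribution function and $\Rightarrow$ for convergence in law.

\begin{maintheorem}
\label{t:main}
Fix $q\geq 2$ and $0<d<1$. There is a constant $V=V(q,d)\in(0,\infty)$ such that for every $0<\eps<1$,
\begin{equation}
\label{e:main}
\log M^*(n,\eps)=nC+\sqrt{nV}\,\Phi^{-1}(\eps)+o(\sqrt n)
\end{equation}
as $n\to\infty$. Moreover, for any laws $P_n$ on $\A^n$ with $I(P_n)=nC+o(\sqrt n)$,
\begin{equation}
\label{e:clt}
\frac{\imath_{P_n}(X,Y)-nC}{\sqrt{nV}}\Rightarrow\mathcal N(0,1).
\end{equation}
\end{maintheorem}

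The constant $V$ is called the {\bf dispersion}. No formula for $C$ is known, and we have none for $V$. We show in Section \ref{s:variance} that $V$ is the limit of $n^{-1}\E\,\Var(\imath_{P_n}(X,Y)\mid X)$ along any sequence as in the theorem. The expansion \eqref{e:main} also holds when the error is averaged over the messages; see Remark \ref{r:avg}.

Strassen's theorem has in general two constants, one for $\eps<1/2$ and one for $\eps>1/2$, because a channel may have several optimal inputs. Here there is only one constant, and the reason is our second result. A {\bf source} is a stationary probability measure $\mu$ on $\A^{\Z}$. We write $\mu_n$ for its marginal on $n$ consecutive letters, and call $\mu$ {\bf optimal} if $I(\mu_n)/n\to C$.

\begin{maintheorem}
\label{t:unique}
Fix $q\geq 2$ and $0<d<1$. There is exactly one optimal source $\mu^*$, and it is ergodic.
\end{maintheorem}

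In particular, $\mu^*$ is invariant under time reversal and under permutations of the alphabet. Our last result concerns the dependence on $d$, and gives the positivity of $V$ in a quantitative form.

\begin{maintheorem}
\label{t:diff}
Fix $q\geq 2$. The function $C(d)$ is continuously differentiable on $(0,1)$, and
\[
V\geq d(1-d)\,C'(d)^2\geq \frac{d}{1-d}\,C(d)^2>0 .
\]
\end{maintheorem}

\subsection{Background and Related Works}
\label{s:background}
Most work on the deletion channel concerns the value of $C$; see the surveys \cite{Mit09,CheRib21}. For the binary alphabet, the behavior as $d\to0$ was found by Kalai, Mitzenmacher and Sudan \cite{KalMitSud10} and by Kanoria and Montanari \cite{KanMon13}. The latter paper also constructs sources which are optimal up to a small error in that regime. Upper bounds for general $d$ appear in \cite{FerDum10,RahDum15,Che19}, and recent work on achievable rates includes \cite{JeoPer26,AghDum26}. Dalai \cite{Dal11} proved that $C$ is continuous in $d$. That it suffices to consider stationary inputs goes back to Dobrushin \cite{Dob67}. We know of no earlier proof of uniqueness of the optimal source, or of differentiability of $C$ on $(0,1)$.

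Second order coding theorems were developed further by Hayashi \cite{Hay09} and by Polyanskiy, Poor and Verd\'u \cite{PolPooVer10}. They are known for some channels with memory, such as the Gilbert--Elliott channel \cite{PolPooVer11} and channels with a state known to both parties \cite{TomTan14}. In those cases an optimal input is explicit or comes from an optimization over a single letter. For the deletion channel, Morozov and Duman \cite{MorDum25} give bounds on codes of a given finite length. The obstacle to an asymptotic result is that the optimal input is unknown, so that no mixing property of it is available. In addition, $\binom{x}{y}$ is a sum over all alignments of two words and is not a local function of them.

Our approach has a parallel in a different problem. Basu and Bhatnagar \cite{BasBha17} proved a central limit theorem for the longest increasing subsequence of a Mallows permutation. They found regeneration times which cut the permutation into independent pieces and turn this global statistic into a sum over the pieces. Their argument, like ours, needs no formula for the mean or the variance. Given the input, the deletion channel regenerates after every letter. Unlike in \cite{BasBha17}, however, the regeneration times cannot be read off from the output, and the information density is not exactly a sum. We show that for an almost optimal input the error is only logarithmic for each cut, and that this is enough.

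Regeneration enters a second time in Theorem \ref{t:unique}. Given two different ergodic optimal sources, we build an input which regenerates at random times and switches between them. These times \emph{can} be read off from the output, and they carry more information than the capacity allows.

Several ideas are borrowed. The switching argument is modeled on the energy--entropy argument against phase coexistence in one dimension, which is due to Landau and, for logarithmic interface costs, to Thouless \cite{Tho69}; see also \cite{SimSok81}. Summing errors of additivity over dyadic scales is a familiar device, used for example by Le Gall \cite{LeG86} for the range of a random walk. We pass from information densities to codes by the bounds of Feinstein \cite{Fei54} and of Verd\'u and Han \cite{VerHan94}. The first step of our converse follows Polyanskiy and Verd\'u \cite{PolVer14}.

\subsection*{Organization of the paper}
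Section \ref{s:construct} sets up notation and constructs optimal sources. In Section \ref{s:regen} we approximate the information density by a sum over conditionally independent blocks, using a moment estimate which is proved in Section \ref{s:moment}. Theorem \ref{t:unique} is proved in Section \ref{s:unique}. In Section \ref{s:variance} we construct $V$ and prove Theorem \ref{t:diff}, and in Section \ref{s:clt} we prove Theorem \ref{t:main}. Section \ref{s:open} lists some open questions.

\section{Constructing Optimal Sources}
\label{s:construct}
Let $X$ have law $P$ on $\A^n$, and let $\xi_1,\ldots,\xi_n$ be i.i.d.\ $\mathrm{Ber}(p)$ variables independent of $X$. For an interval $B\subseteq[n]$, let $X_B$ be the restriction of $X$ to $B$ and let $P_B$ be its law. Let $Y_B$ be the word formed by the letters $X_i$ with $i\in B$ and $\xi_i=1$. We write
\[
Q_B=Q_{P_B},\qquad \imath_B=\imath_{P_B}(X_B,Y_B),\qquad Y=Y_{[n]},\qquad \imath=\imath_{[n]},\qquad N=|Y|.
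\]
A {\bf partition} always means a partition of $[n]$ into intervals, which we call {\bf blocks}. Given $X$, the words $Y_B$ for different blocks are independent, and the conditional law of $Y_B$ depends only on $X_B$.

For a random variable $Z$ we put $\ov Z=Z-\E[Z\mid X]$. Entropy is denoted by $H$. The letter $K$ denotes constants which may change from line to line. They depend only on $q$ and $d$, and stay bounded when $d$ ranges over a compact subset of $(0,1)$.

The following facts are standard (see e.g.\ \cite{Dob67,FerDum10,KanMon13}), and we include their short proofs.

\begin{lemma}
\label{l:basic}
\begin{enumerate}
\item[(i)] For every partition $\Pi$ we have $I(P)\leq\sum_{B\in\Pi}I(P_B)$.
\item[(ii)] The limit defining $C$ exists, and $nC\leq C_n\leq nC+\log(n+1)$.
\item[(iii)] If $P=\E P_\Theta$ is a mixture over a random index $\Theta$, then $0\leq I(P)-\E I(P_\Theta)\leq H(\Theta)$.
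\end{enumerate}
\end{lemma}

\begin{proof}
Since $Y$ is a function of $(Y_B)_{B\in\Pi}$, we have
\[
I(P)\leq H\big((Y_B)_{B\in \Pi}\big)-\sum_B H(Y_B\mid X_B)\leq\sum_B I(P_B).
\]
This proves (i). It follows that $C_n$ is subadditive, so $C=\inf_n C_n/n$. Next, concatenate $r$ independent inputs, each attaining $C_n$. The lengths of the $r$ outputs have joint entropy at most $r\log(n+1)$, and together with $Y$ they determine these outputs. Hence $C_{rn}\geq rC_n-r\log(n+1)$, and letting $r\to\infty$ gives (ii). In (iii), the chain rule shows that the difference equals $I(\Theta;Y)$.
\end{proof}

Define the {\bf gap} of a law $P$ on $\A^n$ by $g(P)=C_n-I(P)\geq0$. If $\Pi$ has $r$ blocks, each of length at most $\ell$, then Lemma \ref{l:basic}(ii) gives
\begin{equation}
\label{e:gap}
\sum_{B\in\Pi}g(P_B)+\Big(\sum_{B\in\Pi}I(P_B)-I(P)\Big)=\sum_{B\in\Pi}C_{|B|}-I(P)\leq g(P)+r\log(\ell+1).
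\end{equation}
Both terms on the left are nonnegative.

For a source $\mu$ the sequence $I(\mu_n)$ is subadditive and bounded by $C_n$. Hence $I(\mu_n)/n$ converges to its infimum, and
\begin{equation}
\label{e:optimal}
\mu\text{ is optimal if and only if }I(\mu_n)\geq nC\text{ for all }n.
\end{equation}

For $0\leq s<m\leq n$, let $\Pi_{m,s}$ be the partition obtained by cutting $[n]$ after each position congruent to $s$ modulo $m$. All its blocks have length $m$, except for at most two shorter ones. Each interval of length $m$ in $[n]$ is a block of $\Pi_{m,s}$ for exactly one $s$.

\begin{lemma}
\label{l:window}
Let $P=P_n$ be laws on $\A^n$ with $g(P_n)=o(n)$. Let $\Theta$ be a uniformly chosen interval of length $m$ in $[n]$, and let $\nu_{n,m}=\E P_\Theta$.
\begin{enumerate}
\item[(i)] For each fixed $m$ we have $\E I(P_\Theta)\geq mC-o(1)$ as $n\to\infty$.
\item[(ii)] Every subsequence has a further subsequence along which $\nu_{n,m}\to\mu_m$ for all $m$, where $\mu$ is an optimal source.
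\end{enumerate}
In particular, an optimal source exists.
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:basic}(i) to $\Pi_{m,s}$ and average over $s$. This gives
\[
I(P)\leq\frac{n-m+1}{m}\,\E I(P_\Theta)+2m\log q,
\]
and (i) follows. By compactness we can pass to a subsequence along which $\nu_{n,m}$ converges for every $m$. The marginals of $\nu_{n,m+1}$ on the first $m$ and on the last $m$ letters both differ from $\nu_{n,m}$ by $o(1)$. So the limits are the marginals of a source $\mu$. By (i), Lemma \ref{l:basic}(iii) and the continuity of $I$, we have $I(\mu_m)\geq mC$ for every $m$.
\end{proof}

\section{The Regenerative Block Representation}
\label{s:regen}
If the receiver were given the words $Y_B$ separately, the channel would be a product over the blocks. But these words cannot be recovered from $Y$, even when $X$ is known. For example, let $X=0110\,1001$ and $\xi=1010\,1011$, with two blocks of length four. The blocks produce $01$ and $101$, so $Y=01101$. The same output arises if they produce $011$ and $01$, or $0110$ and $1$. The next lemma controls the effect of this ambiguity on the information density.

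We shall use the following observation several times. If $\E e^{-\Delta}\leq1$, then $\P(\Delta\leq-t)\leq e^{-t}$ for all $t\geq 0$. Therefore
\begin{equation}
\label{e:onesided}
\E|\Delta|\leq\E\Delta+2\qquad\text{and}\qquad\E(\Delta^-)^2\leq2 .
\end{equation}
By H\"older's inequality it follows that
\begin{equation}
\label{e:holder}
\|\ov\Delta\|_2^2\leq\|\ov\Delta\|_1^{2/3}\,\|\ov\Delta\|_4^{4/3}\leq 2(\E\Delta+2)^{2/3}\,\|\ov\Delta\|_4^{4/3}.
\end{equation}

\begin{lemma}
\label{l:split}
For any law $P$ and any partition $\Pi$, the variable $\Delta=\sum_{B\in\Pi}\imath_B-\imath$ satisfies $\E e^{-\Delta}\leq1$. If $\Pi$ has $r$ blocks of length at most $\ell$, then
\[
\E|\Delta|\leq g(P)+r\log(\ell+1)+2 .
\]
\end{lemma}

\begin{proof}
Write $y$ for the concatenation of the words $y_B$. The outcome $(x,(y_B))$ has probability $P(x)\prod_B W(y_B\mid x_B)$, and if this is positive then $Q_P(y)>0$. The factors $W(y_B\mid x_B)$ cancel against those in $e^{-\Delta}$, so
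\[
\E e^{-\Delta}\leq\sum_{(y_B):\,Q_P(y)>0}\ \prod_B Q_B(y_B)\sum_x\frac{P(x)W(y\mid x)}{Q_P(y)}\leq1 .
\]
The second assertion follows from \eqref{e:onesided} and \eqref{e:gap}.
\end{proof}

The bound in Lemma \ref{l:split} is $o(\sqrt n)$ only when the blocks are longer than $\sqrt n$. To identify the variance we must go down to blocks of bounded length. For this we need a moment estimate which holds for all inputs.

\begin{proposition}
\label{p:moment}
For every $n$ and every law $P$ on $\A^n$ we have $\|\ov\imath\|_4\leq K\sqrt n$.
\end{proposition}

The proof is given in Section \ref{s:moment}. Taking it for granted, we obtain the representation that we need.

\begin{proposition}
\label{p:local}
For every law $P$ on $\A^n$ and all $0\leq s<m\leq n$,
\[
\Big\|\,\ov\imath-\sum_{B\in\Pi_{m,s}}\ov{\imath_B}\,\Big\|_2\leq K\sqrt n\,\Big(m^{-1/7}+\big(g(P)/\sqrt n\big)^{1/3}\Big).
\]
\end{proposition}

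\begin{proof}
Write $g=g(P)$. Let $\Pi^0=\Pi_{m,s}$. Obtain $\Pi^{j+1}$ from $\Pi^j$ by merging consecutive blocks in pairs, leaving the last block alone if their number is odd. Stop at the first $j^*$ for which $\Pi^{j^*}=\{[n]\}$. The blocks of $\Pi^j$ have length at most $\ell_j=2^jm$. Their number is $r_j=\lceil r_0/2^j\rceil$, where $r_0\leq 3n/m$. For $j<j^*$ we have $2^j<r_0$, and so $\ell_j\leq3n$ and $r_j\leq6n/\ell_j$.

Fix $j<j^*$. For $B\in\Pi^{j+1}$ put
\[
\Delta_B=\sum_{B'\in\Pi^j,\ B'\subseteq B}\imath_{B'}-\imath_B .
\]
Lemma \ref{l:split}, applied to $P_B$, gives $\E e^{-\Delta_B}\leq1$. Proposition \ref{p:moment} gives $\|\ov{\Delta_B}\|_4\leq K\sqrt{\ell_j}$. By Lemma \ref{l:basic}(i) and \eqref{e:gap},
\[
\sum_{B\in\Pi^{j+1}}\E\Delta_B\leq\sum_{B'\in\Pi^j}I(P_{B'})-I(P)\leq g+r_j\log(\ell_j+1).
\]
Given $X$, the variables $\ov{\Delta_B}$ are independent and have mean zero. Using \eqref{e:holder} and then the concavity of $u\mapsto u^{2/3}$, we get
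\begin{align*}
\Big\|\sum_{B\in\Pi^{j+1}}\ov{\Delta_B}\Big\|_2^2
&\leq K\ell_j^{2/3}\sum_{B\in\Pi^{j+1}}(\E\Delta_B+2)^{2/3}
\leq K\ell_j^{2/3}r_j^{1/3}\big(g+r_j\log(\ell_j+1)\big)^{2/3}\\
&\leq K(n\ell_j)^{1/3}g^{2/3}+Kn\,\ell_j^{-2/7}.
\end{align*}
The sum of $\sum_{B\in\Pi^{j+1}}\ov{\Delta_B}$ over $j<j^*$ telescopes to $\sum_{B\in\Pi^0}\ov{\imath_B}-\ov\imath$. Take square roots above and add the two geometric series, using $m\leq\ell_j\leq3n$. The result is at most $K(ng)^{1/3}+K\sqrt n\,m^{-1/7}$, as claimed.
\end{proof}

\section{Moment Estimates via a Martingale}
\label{s:moment}
In this section we prove Proposition \ref{p:moment}. Changing one $\xi_i$ can change the probability of the output by a very large factor. This is rare, however, because each word has only $O(n)$ neighbors. Let $\widetilde Y^i$ denote the output when $\xi_i$ is replaced by $1-\xi_i$.

\begin{lemma}
\label{l:flip}
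For every law $P$ on $\A^n$, writing $Q=Q_P$, we have
\[
\sum_{i=1}^n\E\sqrt{Q(\widetilde Y^i)/Q(Y)}\leq Kn .
\]
\end{lemma}

\begin{proof}
An {\bf edit} of a word $y$ is either the deletion of the letter at a specified position, or the insertion of a specified letter into a specified one of the $|y|+1$ slots. We write $ey$ for the result of the edit $e$.

Flipping $\xi_i$ performs an edit of $Y$. If $\xi_i=1$, it deletes the letter at position $\xi_1+\cdots+\xi_i$. If $\xi_i=0$, it inserts $X_i$ after that position. Let $\beta(e)$ be the number of indices $i$ which perform $e$. Summing over all edits of $Y$, we have
\[
\sum_i\sqrt{\frac{Q(\widetilde Y^i)}{Q(Y)}}=\sum_e\beta(e)\sqrt{\frac{Q(eY)}{Q(Y)}}\leq\sum_e\beta(e)^2+\sum_e\frac{Q(eY)}{Q(Y)} .
\]
Two indices $i<i'$ perform the same edit only if $\xi_i=\xi_{i+1}=\cdots=\xi_{i'}=0$. So the first sum on the right has mean at most $n+2n\sum_{k\geq2}d^k\leq2n/p$. The second has mean at most
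\[
\sum_y\sum_eQ(ey)=\sum_{y'}Q(y')\,\#\{(y,e):ey=y'\}.
\]
The number of such pairs $(y,e)$ is $|y'|+q(|y'|+1)$, which is at most $(q+1)(n+1)$ whenever $Q(y')>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:moment}]
Let $Z=\log Q_P(Y)$, and let $Z^{(i)}$ be its value after $\xi_i$ is replaced by an independent copy. The pair $(Z,Z^{(i)})$ is exchangeable, and $Z^{(i)}$ equals either $Z$ or $\log Q_P(\widetilde Y^i)$. Since $(u^+)^4\leq Ke^{u/2}$, Lemma \ref{l:flip} gives
\[
\sum_i\E(Z-Z^{(i)})^4=2\sum_i\E\big((Z^{(i)}-Z)^+\big)^4\leq Kn .
\]
Now $\ov Z$ is the sum of the martingale differences $D_i=\E[Z-Z^{(i)}\mid X,\xi_1,\ldots,\xi_i]$. By Burkholder's inequality \cite{Bur73}, followed by the inequalities of Cauchy--Schwarz and Jensen,
\[
\E\,\ov Z^{\,4}\leq K\,\E\Big(\sum_iD_i^2\Big)^2\leq Kn\sum_i\E D_i^4\leq Kn^2 .
\]
The constant does not depend on $P$. Applying this bound to the point mass at each $x$, and averaging over $x$, gives the same bound for $Z'=\log W(Y\mid X)$. Since $\imath=Z'-Z$, the proposition follows.
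\end{proof}

\section{Uniqueness of the Optimal Source}
\label{s:unique}
In this section we prove Theorem \ref{t:unique}. We first show that different ergodic sources can be told apart at the output. Let $G_1,G_2,\ldots$ be i.i.d.\ with $\P(G_1=k)=pd^{k-1}$ for $k\geq1$, independent of a sequence $(X_i)_{i\in\Z}$ with law $\mu$. For $w\in\A^k$ define
\[
\rho_{\mu,d}(w)=\P\big(X_0\,X_{G_1}\,X_{G_1+G_2}\cdots X_{G_1+\cdots+G_{k-1}}=w\big).
\]
Let $Y^+$ be the output of the channel on the input $X_1X_2\cdots$, and let $Y^-$ be its output on $\cdots X_{-1}X_0$.

\begin{lemma}
\label{l:ident}
\begin{enumerate}
\item[(i)] If $\mu\neq\mu'$ are sources, then $\rho_{\mu,d}(w)\neq\rho_{\mu',d}(w)$ for some word $w$.
\item[(ii)] If $\mu$ is ergodic, then almost surely the number of occurrences of $w$ as a consecutive subword of the first $t$ letters of $Y^+$ is $t\rho_{\mu,d}(w)+o(t)$. The same holds for the last $t$ letters of $Y^-$.
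\end{enumerate}
\end{lemma}

\begin{proof}
The numbers $\rho_{\mu,d}(w)$ are the finite dimensional marginals of the sampled sequence $X_0,X_{G_1},X_{G_1+G_2},\ldots$. A sum of a geometric number of geometric variables is geometric. So, by sampling this sequence once more, we see that $\rho_{\mu,d}$ determines $\rho_{\mu,z}$ for all $d\leq z<1$. For $w\in\A^k$,
\[
(1-z)^{-(k-1)}\rho_{\mu,z}(w)=\sum_{0<i_1<\cdots<i_{k-1}}z^{\,i_{k-1}-(k-1)}\,\mu(X_0X_{i_1}\cdots X_{i_{k-1}}=w).
\]
This power series converges for $|z|<1$, so it is determined by its values on $[d,1)$. Its constant term is $\mu_k(w)$. This proves (i).

For (ii), the sequence $(X_i,\xi_i)_{i\in\Z}$ is ergodic, being the product of an ergodic sequence and an i.i.d.\ one. The event that $\xi_0=1$ and the output of $X_0X_1\cdots$ begins with $w$ has probability $p\rho_{\mu,d}(w)$. Apply Birkhoff's theorem, in both directions of time, to this event and to $\{\xi_0=1\}$, and take the ratio.
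\end{proof}

Now let $\mu\neq\mu'$ be ergodic sources, and let $\ell$ be large. We construct an input of length $n=7\ell$ which regenerates three times. Put $T_0=0$ and $T_4=n$. Let $T=(T_1,T_2,T_3)$ have independent coordinates, with $T_j$ uniform on the integers in $((2j-1)\ell,2j\ell]$. Given $T$, fill the blocks $B_j=(T_{j-1},T_j]$ independently, according to $\mu$ for $j=1,3$ and according to $\mu'$ for $j=2,4$. Call the resulting word $X$, and take $\xi$ independent of $(X,T)$. Let
\[
J_j=\xi_1+\cdots+\xi_{T_j},\qquad J=(J_1,J_2,J_3).
\]
Thus $J$ lists the regeneration times as positions in the output, and knowing $(Y,J)$ is the same as knowing $(Y_{B_1},\ldots,Y_{B_4})$.

\begin{lemma}
\label{l:visible}
As $\ell\to\infty$, we have $H(J\mid Y)=o(\log\ell)$ and $I(T;J)\geq\frac32\log\ell-K$.
\end{lemma}

\begin{proof}
Choose $w$ as in Lemma \ref{l:ident}(i), and let $\rho$ be the average of $\rho_{\mu,d}(w)$ and $\rho_{\mu',d}(w)$. Let $F(t)$ be the number of occurrences of $w$ in the first $t$ letters of $Y$, minus $\rho t$. Fix $j\in\{1,2,3\}$. Suppose that the source of $B_j$ gives $w$ a higher frequency than the source of $B_{j+1}$; otherwise replace $F$ by $-F$.

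Given $T$, we may realize $Y_{B_j}$ as a final segment of the word $Y^-$ for one source, and $Y_{B_{j+1}}$ as an initial segment of an independent word $Y^+$ for the other. By Lemma \ref{l:ident}(ii), $F$ has negative drift as we move away from $J_j$ in either direction. More precisely, there is an almost surely finite random variable $R$, whose law does not depend on $\ell$, such that
\[
F(t)<F(J_j)\qquad\text{whenever }J_{j-1}\leq t\leq J_{j+1}\text{ and }|t-J_j|>R .
\]
Let $\widehat J_j$ be the first integer which maximizes $F$ on the interval $A_j=[(2j-\frac32)p\ell,\,(2j+\frac12)p\ell]$. It is a function of $Y$. By the law of large numbers, $J_j\in A_j\subseteq[J_{j-1},J_{j+1}]$ with probability tending to $1$, and on this event $|\widehat J_j-J_j|\leq R$.

Hence for every $\eta>0$ there is an integer $a$ such that $\P(|\widehat J_j-J_j|>a)\leq\eta$ for all large $\ell$. Revealing first whether this event occurs, we get
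\[
H(J_j\mid Y)\leq\log2+\log(2a+1)+\eta\log(n+1).
\]
As $\eta$ is arbitrary, the first assertion follows.

Given $T_j$, the variable $J_j$ is $\mathrm{Bin}(T_j,p)$. So $Z=T_j-\lfloor J_j/p\rfloor$ satisfies $\E|Z|\leq K\sqrt\ell$. An integer valued variable has entropy at most $\log(1+\E|Z|)+K$, as one sees by comparison with a two-sided geometric law. Thus $H(T_j\mid J_j)\leq\frac12\log\ell+K$. Since $H(T)=3\log\ell$, the second assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:unique}]
The set of optimal sources is nonempty by Lemma \ref{l:window}. It is compact and convex by \eqref{e:optimal} and Lemma \ref{l:basic}(iii). The latter also shows that $\lim_n I(\mu_n)/n$ is an affine function of $\mu$. So if an optimal source is a nontrivial mixture of two sources, then both are optimal. The extreme points of the set of optimal sources are therefore ergodic. By the Krein--Milman theorem, it is enough to rule out two distinct ergodic optimal sources $\mu$ and $\mu'$.

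Given such a pair, construct $X$ as above. Conditionally on $T$ the four blocks are independent, so \eqref{e:optimal} gives $I(X;Y,J\mid T)\geq nC$. Also, $Y$ is independent of $T$ given $X$. Hence by Lemma \ref{l:visible},
\begin{align*}
I(X;Y)=I(X,T;Y)&\geq I(X,T;Y,J)-H(J\mid Y)\\
&\geq I(T;J)+I(X;Y,J\mid T)-H(J\mid Y)\\
&\geq nC+\big(\tfrac32-o(1)\big)\log n .
\end{align*}
For large $\ell$ this contradicts $C_n\leq nC+\log(n+1)$.
\end{proof}

\begin{remark}
\label{r:positive}
The theorem contains the known fact that $C>0$, since otherwise every source would be optimal.
\end{remark}

\section{The Limiting Variance and the Derivative of the Capacity}
\label{s:variance}
We now combine the block representation with uniqueness. For a law $P$ on $\A^n$ define
\[
v(P)=\frac{\E\,\ov\imath^{\,2}}{n},\qquad\kappa(P)=\frac{\E[\,\ov\imath\,\ov N\,]}{npd}.
\]
Here $\ov N=N-np$ has variance $npd$. By Proposition \ref{p:moment} and the Cauchy--Schwarz inequality,
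\begin{equation}
\label{e:cs}
pd\,\kappa(P)^2\leq v(P)\leq K .
\end{equation}

\begin{proposition}
\label{p:variance}
There are finite constants $V$ and $\kappa$, depending only on $q$ and $d$, such that $v(P_n)\to V$ and $\kappa(P_n)\to\kappa$ for all laws $P_n$ on $\A^n$ with $g(P_n)=o(\sqrt n)$.
\end{proposition}

This defines the constant $V$ of Theorem \ref{t:main}. Since the sequence is arbitrary, the convergence is uniform over the laws with $g(P)\leq a_n$, for any fixed sequence $a_n=o(\sqrt n)$.

\begin{proof}
Fix $t\in\{0,1\}$, and for a law $P$ on $\A^n$ put $\sigma(P)=n^{-1/2}\|\ov\imath+t\ov N\|_2$. Then $\sigma(P)\leq K$, and $\sigma(P)^2=v(P)+2t\,pd\,\kappa(P)+t^2pd$. So it suffices to show that $\sigma(P_n)$ has a limit which does not depend on the sequence. Fix $m$, write $P=P_n$, and let $\Theta$ and $\nu=\nu_{n,m}$ be as in Lemma \ref{l:window}.

We first pass to blocks of length $m$. The length $N$ is exactly additive over blocks, and the blocks are independent given $X$. So Proposition \ref{p:local} gives, for each $s$,
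\[
\Big|\sigma(P)-\Big(\frac1n\sum_{B\in\Pi_{m,s}}|B|\,\sigma(P_B)^2\Big)^{1/2}\Big|\leq Km^{-1/7}+o(1).
\]
The average over $s$ of the expression under the square root is $\E\,\sigma(P_\Theta)^2+o(1)$. Therefore
\begin{equation}
\label{e:step1}
\big|\sigma(P)-\big(\E\,\sigma(P_\Theta)^2\big)^{1/2}\big|\leq Km^{-1/7}+o(1).
\end{equation}

Next we replace the laws $P_\Theta$ by their average $\nu$. Choose $\Theta$, draw $X'$ from $P_\Theta$, and let $Y'$ be its output. In this paragraph bars denote centering given $(\Theta,X')$. Put
\[
\Delta=\imath_\nu(X',Y')-\imath_{P_\Theta}(X',Y')=\log\frac{Q_{P_\Theta}(Y')}{Q_\nu(Y')} .
\]
Then $\E e^{-\Delta}\leq1$. By Lemmas \ref{l:basic}(ii) and \ref{l:window}(i),
\[
\E\Delta=I(\nu)-\E I(P_\Theta)\leq\log(m+1)+o(1).
\]
Proposition \ref{p:moment}, applied to $\nu$ and to each $P_\Theta$, gives $\|\ov\Delta\|_4\leq K\sqrt m$. By the triangle inequality and \eqref{e:holder}, for large $n$,
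\begin{equation}
\label{e:step2}
\big|\big(\E\,\sigma(P_\Theta)^2\big)^{1/2}-\sigma(\nu)\big|\leq m^{-1/2}\|\ov\Delta\|_2\leq Km^{-1/7}.
\end{equation}

By Lemma \ref{l:window}(ii) and Theorem \ref{t:unique}, $\nu_{n,m}\to\mu^*_m$. Moreover $\sigma$ is continuous on the set of laws on $\A^m$. Indeed,
\[
m\,\sigma(\nu)^2=\sum_x\nu(x)\,\Var\big(\imath_\nu(x,Y')+t|Y'|\ \big|\ X'=x\big),
\]
and $\nu(x)W(y\mid x)\leq Q_\nu(y)\leq1$. So the term indexed by $x$ is continuous where $\nu(x)>0$, and is $O(\nu(x)\log^2\nu(x))$ as $\nu(x)\to0$. Together with \eqref{e:step1} and \eqref{e:step2} this gives
\[
\limsup_{n\to\infty}\big|\sigma(P_n)-\sigma(\mu^*_m)\big|\leq Km^{-1/7}\qquad\text{for every }m .
\]
It follows that $\sigma(\mu_m^*)$ is a Cauchy sequence, and that $\sigma(P_n)$ converges to its limit.
\end{proof}

To prove Theorem \ref{t:diff} we vary the retention probability $p$. For the rest of this section we write $I_p(P)$ for the mutual information and $c(p)=C(1-p)$ for the capacity. The quantities $g$, $\kappa(P)$ and $\kappa$ always refer to the parameter $p$.

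\begin{lemma}
\label{l:taylor}
If $p+h\in(0,1)$ and $nh^2\leq1$, then every law $P$ on $\A^n$ satisfies
\[
\big|I_{p+h}(P)-I_p(P)-nh\,\kappa(P)\big|\leq Kn^{3/2}h^2 .
\]
\end{lemma}

\begin{proof}
The factor $p^{|y|}d^{n-|y|}$ cancels in $W(y\mid x)/Q_P(y)$. So $\imath$ is a function of $(X,\xi)$ which does not depend on $p$. The density of the law of $\xi$ at $p+h$ with respect to its law at $p$ is
\[
\Lambda=\prod_{i=1}^n\Big(1+\frac{h(\xi_i-p)}{pd}\Big)=1+\frac{h\ov N}{pd}+\Lambda',
\]
where $\Lambda'$ collects the terms of degree at least two. By orthogonality,
\[
\|\Lambda'\|_2^2=\Big(1+\frac{h^2}{pd}\Big)^n-1-\frac{nh^2}{pd}\leq K(nh^2)^2 .
\]
Since $\Lambda$ has mean one and is independent of $X$, we have $I_{p+h}(P)-I_p(P)=\E[\,\ov\imath\,(\Lambda-1)]$. This equals $nh\,\kappa(P)+\E[\,\ov\imath\,\Lambda']$, and Proposition \ref{p:moment} bounds the last term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:diff}]
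For small $h\neq0$ let $n=\lceil|h|^{-4/3}\rceil$. Let $P$ and $P'$ be laws on $\A^n$ which maximize $I_p$ and $I_{p+h}$ respectively. Both $\sqrt n\,h^2$ and $n^{-1}\log(n+1)$ are at most $K|h|^{5/4}$. So Lemmas \ref{l:basic}(ii) and \ref{l:taylor} give
\begin{equation}
\label{e:sandwich}
h\,\kappa(P)-K|h|^{5/4}\leq c(p+h)-c(p)\leq h\,\kappa(P')+K|h|^{5/4}.
\end{equation}
We have $g(P)=0$. By Lemma \ref{l:taylor} and \eqref{e:cs},
\[
g(P')\leq\big(I_p(P)-I_{p+h}(P)\big)+\big(I_{p+h}(P')-I_p(P')\big)\leq Kn|h|\leq Kn^{1/4}.
\]
By Proposition \ref{p:variance}, both $\kappa(P)$ and $\kappa(P')$ tend to $\kappa$ as $h\to0$. Hence $c$ is differentiable at $p$, with $c'(p)=\kappa$.

To see that $c'$ is continuous, add the lower bounds in \eqref{e:sandwich} for $h$ and $-h$, using the same $P$. This gives $c(p+h)+c(p-h)-2c(p)\geq-K|h|^{5/4}$, locally uniformly in $p$. Put $D_h(p)=(c(p+h)-c(p))/h$. For small $h>0$ it follows that $D_{h/2}\leq D_h+Kh^{1/4}$ and $D_{-h/2}\geq D_{-h}-Kh^{1/4}$. Iterating,
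\[
D_{-h}-Kh^{1/4}\leq c'\leq D_h+Kh^{1/4}.
\]
The two bounds are continuous in $p$ and converge pointwise to $c'$ as $h\to0$. So $c'$ is both upper and lower semicontinuous.

Letting $n\to\infty$ in \eqref{e:cs} gives $V\geq pd\,c'(p)^2$. In view of Remark \ref{r:positive}, it remains to show that $c'(p)\geq c(p)/p$. This follows from the inequality $c(\lambda p)\leq\lambda c(p)$ for $0<\lambda<1$, due to Rahmati and Duman \cite{RahDum15}, which can be proved as follows. The channel with retention probability $\lambda p$ first retains letters with probability $\lambda$, producing a word $X'$ whose length $N'$ is independent of $X$. It then retains the letters of $X'$ with probability $p$, producing $Y$. With $C_k$ taken at the parameter $p$, we get
\[
I(X;Y)\leq I(X;Y\mid N')\leq I(X';Y\mid N')\leq\E\,C_{N'}\leq\lambda n\,c(p)+\log(n+1).\qedhere
\]
\end{proof}

\section{Feinstein's Lemma and a CLT for the Information Density}
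\label{s:clt}
In this section we prove Theorem \ref{t:main}. The law of a random codeword from a good code can have a gap of order $\sqrt n$, so \eqref{e:clt} does not apply to it. We therefore first prove a limit theorem for sums over blocks under a weaker hypothesis.

\begin{proposition}
\label{p:clt}
Let $P=P_n$ be laws on $\A^n$ with $g(P_n)=O(\sqrt n)$, where $n$ runs through an infinite set of integers. Let $\ell=\lceil n^{2/3}\rceil$ and $S=\sum_{B\in\Pi_{\ell,0}}\imath_B$. Then
\[
\E\big(\E[S\mid X]-nC\big)^+=o(\sqrt n)\qquad\text{and}\qquad\frac{\ov S}{\sqrt{nV}}\Rightarrow\mathcal N(0,1).
\]
\end{proposition}

\begin{proof}
The number of blocks is $r=O(n^{1/3})$. Let $G$ be an event of positive probability determined by $X$, and let $P^G$ be the law of $X$ given $G$. Define $Q_B^G$, $\imath_B^G$ and $S^G$ using $P^G$ in place of $P$. On $G$ we have
\[
S-S^G=\sum_B\Delta_B,\qquad\text{where}\quad\Delta_B=\log\frac{Q^G_B(Y_B)}{Q_B(Y_B)}\leq\log\frac1{\P(G)}\quad\text{and}\quad\E[e^{-\Delta_B}\mid G]\leq1 .
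\]

For the first assertion take $G=\{\E[S\mid X]>nC\}$, which we may assume has positive probability. By Lemma \ref{l:basic}(ii), $\E[S^G\mid G]\leq nC+r\log(\ell+1)$. Hence
\[
\E\big(\E[S\mid X]-nC\big)^+=\P(G)\big(\E[S\mid G]-nC\big)\leq r\log(\ell+1)+r\,\P(G)\log\frac1{\P(G)}=o(\sqrt n).
\]

Next we show that $\Var(S\mid X)/n\to V$ in probability. Suppose that along some subsequence the events $G=G_n$ have probability at least $\delta>0$. By Lemma \ref{l:basic}(iii), $\P(G)g(P^G)\leq g(P)+\log2$, so $g(P^G)=O(\sqrt n)$. By \eqref{e:gap}, the gaps of the block laws $P^G_B$ add up to $O(\sqrt n)$. So at most $O(\sqrt n\,\ell^{-1/3})=o(n/\ell)$ of them exceed $\ell^{1/3}$. These blocks and the last block satisfy $v(P_B^G)\leq K$. All other blocks satisfy $v(P^G_B)=V+o(1)$ uniformly, by Proposition \ref{p:variance}. Therefore
\[
\E\big[\Var(S^G\mid X)\,\big|\,G\big]=\sum_B|B|\,v(P^G_B)=nV+o(n).
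\]
By \eqref{e:onesided}, the $L^2$ norm of $S-S^G$ under $\P(\,\cdot\mid G)$ is at most $r(\log\delta^{-1}+2)=o(\sqrt n)$. It follows that $\E[\Var(S\mid X)\mid G]=nV+o(n)$ as well. For any $\eta>0$, this is impossible when $G=\{\Var(S\mid X)>n(V+\eta)\}$ or $G=\{\Var(S\mid X)<n(V-\eta)\}$. So the probabilities of these two events tend to zero.

Given $X$, the variable $\ov S$ is a sum of the independent centered variables $\ov{\imath_B}$. By the Berry--Esseen theorem, its conditional distribution function differs from that of $\mathcal N(0,\Var(S\mid X))$ by at most
\[
K\,\Var(S\mid X)^{-3/2}\sum_B\E\big[\,|\ov{\imath_B}|^3\,\big|\,X\big].
\]
By Proposition \ref{p:moment}, the sum has mean at most $Kr\ell^{3/2}=o(n^{3/2})$. Since $V>0$ by Theorem \ref{t:diff}, the bound tends to zero in probability. Averaging over $X$ gives the second assertion.
\end{proof}

We need two facts about codes. The first is classical, and holds for any channel with finitely many inputs and outputs.

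\begin{theorem}[Feinstein's Lemma \cite{Fei54}, see also \cite{PolPooVer10}]
\label{t:feinstein}
For every law $P$ on $\A^n$, every integer $M\geq1$ and every $t>0$, there is a code of size $M$ with error at most $\P(\imath\leq\log M+t)+e^{-t}$.
\end{theorem}

The second is a version of the converse bound of Verd\'u and Han \cite{VerHan94}.

\begin{lemma}
\label{l:converse}
Take a code of size $M$ with error at most $\eps$. Let $U$ be uniform on $[M]$, and let $P$ be the law of $X=x(U)$. For any partition $\Pi$, the sum $S=\sum_{B\in\Pi}\imath_B$ satisfies
\[
\E\Big(\P\big(S\leq\log(M/n)\,\big|\,X\big)-\eps\Big)^+\leq\frac1n .
\]
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the event that $\psi(Y)=U$ and $S\leq\log(M/n)$. An outcome $(u,(y_B))$ in $\mathcal E$ has probability
\[
\frac1M\prod_BW\big(y_B\mid x(u)_B\big)\leq\frac1n\prod_BQ_B(y_B).
\]
For each $(y_B)$ at most one value of $u$ gives an outcome in $\mathcal E$. Hence $\P(\mathcal E)\leq1/n$. On the other hand, $\P(\mathcal E\mid U)$ is at least the positive part of $\P(S\leq\log(M/n)\mid X)-\eps$.
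\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We know from Section \ref{s:variance} that $0<V<\infty$. We begin with \eqref{e:clt}. Here $g(P_n)=o(\sqrt n)$. Let $S$ be as in Proposition \ref{p:clt}. By Lemma \ref{l:split} we have $\E|S-\imath|=o(\sqrt n)$, and in particular $\E S=nC+o(\sqrt n)$. Together with the first assertion of Proposition \ref{p:clt}, this gives $\E\,|\E[S\mid X]-nC|=o(\sqrt n)$. So $\imath-nC-\ov S$ is $o(\sqrt n)$ in $L^1$, and \eqref{e:clt} follows from the second assertion.

To prove \eqref{e:main}, fix a real number $b$ and let $M=\lceil\exp(nC+b\sqrt n)\rceil$. Since $C>0$, we have $\log M=nC+b\sqrt n+o(1)$.

Suppose first that $b<\sqrt V\,\Phi^{-1}(\eps)$. Apply Theorem \ref{t:feinstein} with $t=\log n$ and a law attaining $C_n$. By \eqref{e:clt}, the bound on the error tends to $\Phi(b/\sqrt V)<\eps$. Hence $M^*(n,\eps)\geq M$ for all large $n$.

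Conversely, suppose that $M^*(n,\eps)\geq M$ for infinitely many $n$. We must show that $b\leq\sqrt V\,\Phi^{-1}(\eps)$. For these $n$, discard codewords to get a code of size exactly $M$ with error at most $\eps$. Let $P$ be as in Lemma \ref{l:converse}.

We first bound the gap of $P$. By Lemma \ref{l:converse} for the partition with one block, outside an event of probability at most $2/((1-\eps)n)$ we have
\[
\P\big(\imath>\log(M/n)\,\big|\,X\big)\geq\frac{1-\eps}2 .
\]
When this holds, Chebyshev's inequality gives
\[
\E[\imath\mid X]\geq\log(M/n)-\sqrt{\frac{2\,\Var(\imath\mid X)}{1-\eps}} .
\]
On the exceptional event we use that $\E[\imath\mid X]$ is a relative entropy, and so is nonnegative. Taking expectations and using Proposition \ref{p:moment}, we get $I(P)\geq nC-O(\sqrt n)$. Thus $g(P)=O(\sqrt n)$.

Now Proposition \ref{p:clt} applies to $P$. It shows that the sum $S$ defined there satisfies
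\[
\liminf_n\P\big(S\leq\log(M/n)\big)\geq\Phi(b/\sqrt V).
\]
By Lemma \ref{l:converse} for the partition $\Pi_{\ell,0}$, this probability is at most $\eps+1/n$. Hence $\Phi(b/\sqrt V)\leq\eps$, as required.
\end{proof}

\begin{remark}
\label{r:avg}
Suppose only that the error probability averaged over the messages is at most $\eps$. By Markov's inequality, a fraction at least $\delta/(\eps+\delta)$ of the codewords form a code with error at most $\eps+\delta$. Letting $n\to\infty$ and then $\delta\to0$ shows that \eqref{e:main} holds for average error with the same $V$.
\end{remark}

\section{Concluding Remarks and Open Questions}
\label{s:open}
Cutting the deletion channel at its hidden regeneration times gave the second order term for optimal codes without any knowledge of the first. We end with some questions which the method leaves unanswered.

\begin{enumerate}
\item How large is the remainder in \eqref{e:main}? For most memoryless channels it is $O(\log n)$ \cite{Str62,PolPooVer10}. Our proof gives no rate, because the convergence $\nu_{n,m}\to\mu_m^*$ comes from compactness. A quantitative form of Theorem \ref{t:unique} would give one.

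\item What does $\mu^*$ look like? We do not know how fast its correlations decay, or whether it gives positive probability to every word.

\item Is $C(d)$ analytic on $(0,1)$? Is it convex? The second question is discussed in \cite{Dal11,RahDum15}. The proof of Theorem \ref{t:diff} gives convexity only up to an error of order $|h|^{5/4}$ at scale $h$.

\item Does Theorem \ref{t:main} extend to all the synchronization channels of \cite{Dob67}? Lemma \ref{l:split} holds for them with the same proof. Lemma \ref{l:ident}(i) can fail, for example when two input letters have the same output law. In general one should therefore allow two dispersions, as in Strassen's theorem.
\end{enumerate}

\end{document}
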